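\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\VV{\mathbb{V}}
\newcommand\WW{\mathbb{W}}
\newcommand\MM{\mathbb{M}}
\newcommand\OO{\mathcal{O}}
\newcommand\XX{\mathcal{X}}
\newcommand\LL{\mathcal{L}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fs{\mathfrak{s}}

\title[Smooth subvarieties of period images]{Smooth subvarieties of period images over number rings}
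\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Shafarevich conjecture for canonically polarized varieties which are the base of a smooth projective family with immersive period map: over a given number ring, and with the Hilbert polynomials fixed, there are only finitely many. The weight, the Hodge numbers and the monodromy group of the family are arbitrary. We also prove an analogue of the theorem of Lawrence--Sawin, in every codimension, in which the ambient abelian variety is replaced by a period image. The proof rests on a bound for the Hodge level of every family over a variety with dense integral points, which requires neither big monodromy nor semisimplicity of Galois representations.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

The Shafarevich conjecture predicts that only finitely many canonically polarized varieties of a given type have good reduction outside a given finite set of places. Here are its principal known cases.
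\begin{description}
\item[Faltings] Curves of genus at least two \cite{Fal}.
\item[Lawrence--Sawin] Smooth ample hypersurfaces in abelian varieties of dimension at least four \cite{LS}. Javanpeykar--Mathur extended this to finitely generated rings \cite{JM}.
\item[Kr\"amer--Maculan] Under further conditions, varieties with globally generated cotangent bundle \cite{KM1,KM2}; see also \cite{JKLM}.
\end{description}

All these varieties are immersed in their Albanese variety, and the proofs depend on the abelian part of the fundamental group. The non-abelian counterpart of an Albanese map is a period map. In this paper we treat the varieties which are immersed by the period map of a smooth projective family. Throughout, $K\subset\CC$ is a number field, $S$ is a finite set of finite places, and $\OO=\OO_{K,S}$.

\begin{theorem}[Main Result]\label{thm:main}
Fix integers $N,i$ and polynomials $P,Q$. Consider the closed subschemes $X\subset\PP^N_\OO$ and $Y\subset X\times\PP^N_\OO$ with Hilbert polynomials $P$ and $Q$ such that
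\begin{enumerate}
\item $X$ is smooth over $\OO$, with geometrically connected fibres and $\omega_{X/\OO}$ ample;
\item the projection $g:Y\to X$ is smooth, and the period map of $R^ig_*\QQ$ on $X_\CC$ is an immersion.
\end{enumerate}
Then the varieties $X_K$ fall into finitely many isomorphism classes.
\end{theorem}

If the ambient variety is fixed, as in \cite{LS}, the subvarieties themselves are finite in number.

\begin{theorem}\label{thm:sub}
Let $\mathcal M\subset\PP^N_\OO$ be a locally closed subscheme with smooth geometrically connected generic fibre. Let $g:Y\to\mathcal M_K$ be a smooth projective morphism such that $\VV=R^ig_*\QQ$ has immersive period map. Fix a polynomial $P$. There are only finitely many $\OO$-smooth closed subschemes $X\subset\PP^N_\OO$ with geometrically connected fibres and Hilbert polynomial $P$ such that $X\subset\mathcal M$ and $\VV$ has the same connected algebraic monodromy group on $X_\CC$ as on $\mathcal M_\CC$.
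\end{theorem}

If $\mathcal M$ is projective, the last condition holds for every smooth positive-dimensional complete intersection of ample divisors, by the Lefschetz theorem. For instance, $\mathcal M_\CC$ may be an irreducible compact Shimura variety of Hodge type and of rank at least two. Its complete intersections of dimension at least two, and all their finite \'etale covers, have trivial Albanese variety.

We follow the $p$-adic method of Lawrence--Venkatesh \cite{LV}, together with the idea from \cite{LS} of twisting the cohomology of $X$ by a varying local system. Those papers need a big monodromy theorem. To prove finiteness one needs it over every subvariety of the moduli space, and in \cite{LS,JKLM,KM2} it comes from convolution of perverse sheaves on an abelian variety. There is no such tool here. We therefore prove a criterion which applies to an arbitrary monodromy group. It involves only the \emph{level} of a simple factor of the monodromy Lie algebra, that is, the largest $j$ for which its Hodge component of type $(j,-j)$ is non-zero (compare \cite{BKU}). We say that a variety over $K$ has \emph{dense integral points} if the $\OO$-points of some model of finite type are Zariski dense.

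\begin{theorem}\label{thm:level}
Let $Z$ be a smooth geometrically connected quasi-projective variety over $K$ with dense integral points, and let $g:Y\to Z$ be smooth and projective. Let $\fs$ be a simple factor of largest level $\ell$ in the complex monodromy Lie algebra of $R^ig_*\QQ$, and put $\Lambda=2+\log_2\dim\fs$. Then
\[
\ell\le\max\,(768\,\Lambda^2,\ 2\Lambda\dim Z).
\]
\end{theorem}

We do not treat period maps which are only generically finite, nor base rings of higher dimension.

\subsection*{Outline of proof}
An infinite set of varieties as in Theorem \ref{thm:main} yields a family $f:\XX\to Z$ of $n$-folds over a base with dense integral points, and a variation of Hodge structure on $\XX$. We must show that the period images of the fibres do not move. Suppose that they do. Let $\WW$ be the tensor construction whose top Hodge piece is the Griffiths line bundle, and put $\MM_k=R^nf_*\WW^{\otimes k}$.
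\begin{enumerate}
\item The irreducible constituents of $\MM_k$ have rank polynomial in $k$. By Theorem \ref{thm:level}, which we prove in Section \ref{sec:level}, the level of $\MM_k$ is $O(\log^2k)$.
\item A Schwarz lemma then shows that, on each constituent, the curvature operators of the Hodge bundles lie within $o(k)$ of a space of bounded dimension.
\item On the top Hodge bundle the curvature is, to leading order, $k$ times a Toeplitz operator. Its symbol is the squared speed $c$ at which the period images move (Lemma \ref{lem:toeplitz}).
\item By the Ax--Schanuel theorem, the horizontal derivatives of $c$ span an infinite-dimensional space, even along a single orbit of a certain Hamiltonian flow (Corollary \ref{cor:orbit}). As $k\to\infty$, this contradicts (2) and (3).
\end{enumerate}

\section{Monodromy, level and the Ax--Schanuel theorem}

A \emph{variation} is a polarizable variation of rational Hodge structure which admits a lattice, on a smooth connected quasi-projective complex variety. The \emph{monodromy algebra} $\fh$ of a variation $\VV$ is the Lie algebra of the Zariski closure of its monodromy group. It is semisimple, it is a subvariation of $\End\VV$, and it contains the values of the Higgs field $\theta$ and of its adjoint $\theta^*$ \cite{Del71,And}.

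After a finite \'etale cover the algebraic monodromy group is connected. Each simple factor $\fs$ of $\fh_\CC$ is then a complex variation $\bigoplus\fs^j$, where $\fs^j$ has type $(j,-j)$. The level $\ell(\VV)$ is the largest level of such a factor, or $0$ if $\fh=0$. Each ideal of $\fh_\CC$ has a flag variety $\check D$ of Hodge filtrations, homogeneous under its adjoint group, and a locally defined period map $\Phi$ to $\check D$. The monodromy of a singular subvariety means that of its smooth locus. We use the following results.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The variation $\VV_\CC$ is an orthogonal sum of complex variations with irreducible monodromy. The Hodge decomposition of an irreducible local system is unique up to a shift \cite[1.13]{Del87}. In particular, levels depend only on the local system.
\item\label{H2} The connected monodromy group of an irreducible subvariety is normalized by its generic Mumford--Tate group, and hence by the Mumford--Tate group of each of its points \cite{And}. It is trivial exactly when the period map is constant on the subvariety.
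\item\label{H3} The germ on which a flat rational tensor remains a Hodge class is a union of branches of algebraic subvarieties \cite{CDK}.
\item\label{H4} (Ax--Schanuel \cite[Theorem 1.1]{BT}.) Let $\Gamma$ be an irreducible analytic germ with Zariski closure $W$. Let $\check D$ be the flag variety of an ideal of the monodromy algebra of $W$. The Zariski closure in $W\times\check D$ of the graph of $\Phi|_\Gamma$ has dimension at least $\dim\Gamma+\dim\check D$.
\end{enumerate}

The next observation is well known; see \cite{Rob}.

\begin{lemma}\label{lem:gaps}
Choose simple roots of $\fs$ of non-negative Hodge degree. Then each has degree $0$ or $1$.
\end{lemma}
\begin{proof}
The maximal parabolic subalgebra attached to a simple root of degree at least $2$ contains $F^{-1}\fs$. By Griffiths transversality it is a flat subbundle. It is thus invariant under monodromy, so it is an ideal of $\fs$, which is absurd.
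\end{proof}

We need a form of the Ahlfors--Schwarz lemma whose constant does not depend on the rank.

\begin{lemma}\label{lem:schwarz}
Let $E^0\oplus\dots\oplus E^w$ be a polarized complex variation on the unit disc. The operator norm of $\theta=\theta(\partial_t)$ satisfies $\|\theta\|\le(w+1)/(1-|t|^2)$.
\end{lemma}
\begin{proof}
Let $a_p$ be the squared norm of $\theta:E^p\to E^{p-1}$. Put $b_p=p(w+1-p)/2$, so that $2b_p-b_{p-1}-b_{p+1}=1$, and put $u=\max_{1\le p\le w}a_p/b_p$. For $r<1$, the function $v=2r^2/(r^2-|t|^2)^2$ satisfies $\partial_t\partial_{\bar t}\log v=v$. It suffices to show that $u\le v$ on $|t|<r$.

Suppose that $u/v$ has a positive maximum at $t_0$, where $u=a_p/b_p$. Choose holomorphic sections $e$ of $E^p$ and $e'$ of $(E^{p-1})^\vee$, with vanishing covariant derivative at $t_0$, such that
\[
\tilde u=\frac{|e'(\theta e)|^2}{b_p|e|^2|e'|^2}\le u
\]
is an equality at $t_0$. The curvature of the Hodge bundles is $[\theta^*,\theta]$. Hence at $t_0$ we have
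\[
v\ge\partial_t\partial_{\bar t}\log\tilde u\ge2a_p-a_{p-1}-a_{p+1}\ge u.\qedhere
\]
\end{proof}

For an irreducible representation $U$ of a simple Lie algebra $\fs$, let $a(U)$ be the largest value of a weight of $U$ on a coroot.

\begin{lemma}\label{lem:reps}
\begin{enumerate}
\item If $h\in\fs$ is semisimple and $\ad h$ has its eigenvalues in $[-1,1]$, then the eigenvalues of $h$ on $U$ have absolute value at most $a(U)\log_2\dim U$.
\item For each $\rho\geq 1$ there is an $\epsilon>0$, depending only on $\rho$, such that $\dim U\ge\epsilon\, a(U)^{\min(\rk\fs,\rho)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $h$ dominant, and let $\nu$ be the highest weight. The longest element $w_0$ of the Weyl group is a product of reflections in orthogonal roots $\beta_j$, so $\nu-w_0\nu=\sum\langle\nu,\beta_j^\vee\rangle\beta_j$. If $s$ terms are non-zero, the Weyl orbit of $\nu$ has at least $2^s$ elements. The eigenvalues of $h$ have sum zero and lie in an interval of length $(\nu-w_0\nu)(h)\le s\,a(U)$.

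(2) Some weight takes the value $a(U)$ on a simple coroot. Restrict to a connected subdiagram with $\rho'=\min(\rk\fs,\rho)$ nodes which contains it. The highest weight of some constituent takes a value $\gg_\rho a(U)$ on one of the simple coroots of this subdiagram. At least $\rho'$ positive coroots involve that simple coroot, and Weyl's dimension formula gives the claim.
\end{proof}

\section{Integral points and the level}\label{sec:level}

In this section we prove Theorem \ref{thm:level}. The use of a generic Frobenius and of purity comes from \cite[\S\S10--11]{LV}. There the Frobenius centralizer must be small compared with the monodromy group, which may fail for us. We avoid this by discarding the Frobenius eigenspaces of large dimension.

Let $\mathbf S$ be a simple adjoint complex group of classical type, with Lie algebra $\fs$, and let $U$ be the standard representation of $\fs$. Let $\mathbf P$ be a parabolic subgroup, with unipotent radical $\mathbf N=\exp\fn$. Let $\mathbf L\subset\mathbf P$ be a connected reductive subgroup with maximal torus $\mathbf T$, and let $\mathbf C$ be the centralizer of $\mathbf T$ in $\mathbf S$. Roots are taken with respect to a maximal torus of $\mathbf P$ containing $\mathbf T$.

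Fix $b\ge1$. Let $U_b\subset U$ be the sum of those weight spaces of $\operatorname{Lie}\mathbf T$ which have dimension at most $b$. Let $u=\dim U_b$, and let $e$ be the projector onto $U_b$ along the other weight spaces. Every root vector $A$ satisfies $eAe=A$ or $eAe=0$. Let $\Omega=-\Omega$ be the set of roots of the first kind, and $\Omega_{\mathbf P}$ the subset of those which occur in $\mathbf P$.

The character $\chi=\sum_{\alpha\in\Omega_{\mathbf P}}\alpha|_{\mathbf T}$ is the determinant of $\mathbf T$ on $e\fn e$. This space is stable under the normalizer of $\mathbf T$ in $\mathbf L$. Thus $\chi$ is invariant under the Weyl group of $\mathbf L$, and it extends to a character of $\mathbf L$.

\begin{lemma}\label{lem:codim}
Let $\mu$ be a cocharacter of $\mathbf T$ whose weights on $\fs$ lie in $[-\ell,\ell]$. Let $F_\mu\in\check D$ be the filtration which it defines, and let $F\in\mathbf L\cdot F_\mu$. Then
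\[
\codim_{\check D}(\mathbf C\mathbf N\cdot F)\ \ge\ \frac1{4\ell}\sum_{\alpha\in\Omega}|\langle\alpha,\mu\rangle|+\frac{\langle\chi,\mu\rangle}{2\ell}-bu.
\]
\end{lemma}
\begin{proof}
The right side does not change if we conjugate $\mu$ by the Weyl group of $\mathbf L$. The open cells centred at the $\mathbf T$-fixed points cover $\mathbf L\cdot F_\mu$. So we may assume that $F=\exp(A)F_\mu$ with $A\in(\operatorname{Lie}\mathbf L)^{<0}$, where degrees refer to $\mu$. Now $A$ normalizes $\fn$, we have $\mathbf N\cdot F_\mu=\exp(\fn^{<0})F_\mu$, and $\mathbf C$ fixes $F_\mu$. Therefore
\[
\mathbf C\mathbf N\cdot F\subset\exp\big(\mathbf C\cdot(A+\fn^{<0})\big)F_\mu
\]
inside the open cell $\exp(\fs^{<0})F_\mu$.

The projection $\fs^{<0}\to e\fs^{<0}e$ is $\mathbf C$-equivariant, and $\mathbf C$ acts on its target through a group of dimension at most $bu$. Hence the codimension is at least
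\[
\dim e\fs^{<0}e-\dim e\fn^{<0}e-bu=\#\{\alpha\in\Omega_{\mathbf P}:\langle\alpha,\mu\rangle>0\}-bu.
\]
The number of roots on the right is at least $(2\ell)^{-1}\sum_{\alpha\in\Omega_{\mathbf P}}(|\langle\alpha,\mu\rangle|+\langle\alpha,\mu\rangle)$. Finally, $\Omega=\Omega_{\mathbf P}\cup-\Omega_{\mathbf P}$.
\end{proof}

\begin{lemma}\label{lem:spread}
Suppose that $\mu$ has at least $\ell+1$ distinct weights on $U$, and that $\ell\ge768\Lambda^2$, where $\Lambda=2+\log_2\dim\fs$. Then $b$ can be chosen so that
\[
u\ge\ell/\Lambda\qquad\text{and}\qquad\sum_{\alpha\in\Omega}|\langle\alpha,\mu\rangle|\ge12\,\ell\,bu.
\]
\end{lemma}
\begin{proof}
By the pigeonhole principle there is a power $b$ of $2$ such that $r\ge\ell/\Lambda$ weights of $\mu$ have multiplicity in $(b/2,b]$. Their weight spaces lie in $U_b$, so $u\ge r\geq4$. Let $\mu_1,\dots,\mu_u$ be the weights of $\mu$ on $U_b$. They differ by integers, so
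\[
\sum_{i,j}|\mu_i-\mu_j|\ge u\cdot\frac b2\cdot\Big\lfloor\frac{r^2}4\Big\rfloor\ge\frac{bur^2}{16}\ge48\,\ell\,bu.
\]
The sum in the statement is the sum of the absolute values of the weights of $\mu$ on $\End U_b$, $\operatorname{Sym}^2U_b$ or $\bigwedge^2U_b$, according to the type. In the last two cases the $\mu_i$ are symmetric about $0$, so $\sum_{i,j}|\mu_i+\mu_j|=\sum_{i,j}|\mu_i-\mu_j|\ge u\sum_i|\mu_i|$. In every case the sum in the statement is thus at least a quarter of $\sum_{i,j}|\mu_i-\mu_j|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Assume $\ell\ge768\Lambda^2$. By Lemma \ref{lem:gaps}, the factor $\fs$ is of classical type, and its standard representation has at least $\ell+1$ distinct Hodge weights.

We may enlarge $K$ and $S$. So we may assume that $g$ extends to a smooth projective morphism over a smooth model of $Z$. By the Chevalley--Weil theorem, we may also assume that the monodromy group is connected. Let $\Sigma$ be a dense set of integral points. Whenever $\Sigma$ is partitioned into finitely many sets, we may replace it by one which is dense.

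\smallskip\noindent\emph{Step 1: the monodromy algebra in each realization.}
For $x\in\Sigma$, write $V_x$ for $\mathrm H^i(Y_x)$ in Betti, \'etale or de Rham cohomology. Choose a smooth compactification over $K$ of the $m$-fold fibre power of $Y$ over $Z$. Let $I^m_x\subset V_x^{\otimes m}$ be the image of its cohomology under restriction and the K\"unneth projection. By the theorem of the fixed part \cite{Del71}, $I^m_x$ is the space of monodromy invariants.

Since the monodromy group is reductive and $V_x$ is self-dual, $\fh_x$ is the annihilator in $\End V_x$ of all the $I^m_x$. This description makes sense in each realization. It shows that $\fh_x$ is normalized by the Galois group, is horizontal for the Gauss--Manin connection, and is respected by the $p$-adic comparison isomorphisms.

\smallskip\noindent\emph{Step 2: the choice of $p$.}
By Faltings' finiteness lemma \cite[Lemma 2.3]{LV}, we may assume that the semisimplified Galois representation $V_x^{\mathrm{ss}}$ is independent of $x\in\Sigma$ for one prime, and hence for all primes.

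We use the following results of Serre \cite{Ser81}; see also \cite[\S\S6--7]{LP}. After a finite extension of $K$, the Zariski closure of the Galois image is connected for every prime, and its rank does not depend on the prime. For a set of places of density one, the eigenvalues of Frobenius generate a torsion-free group of that rank. Take $K$ Galois over $\QQ$. Choose an odd prime $p$, split completely in $K$, such that all places above $p$ belong to this set and lie outside $S$.

Fix an isomorphism $\overline\QQ_p\cong\CC$. The places above $p$ correspond to the embeddings of $K$ in $\CC$. Let $v$ correspond to the given embedding and $v'$ to its complex conjugate.

Let $G_x$ be the Zariski closure of the Galois image on the $p$-adic realization $V_x$. It is connected, and its reductive quotient is independent of $x$. For $w\in\{v,v'\}$, the functor $D_{\mathrm{cris}}$ at $w$ is a fibre functor on the representations of $G_x$. Over $\CC$ it is isomorphic to the forgetful functor. We may therefore regard $G_x$ as a group of automorphisms of $V_{x,\mathrm{dR}}\otimes_w\CC$. This group normalizes $\fh_x$, it contains the crystalline Frobenius $\varphi$, and one of its cocharacters splits the Hodge filtration. By \cite{KaMe} and the choice of $p$, the semisimple part $\varphi_s$ generates a Zariski dense subgroup of a maximal torus of $G_x$.

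Let $\fs_x$ be the simple factor of the \'etale realization of $\fh_x\otimes\CC$ which corresponds to $\fs$ at $v$. At $v'$ it corresponds to a factor of the conjugate variation. All we need to know about that factor is that its level is at most $\ell$. By \cite{BoTi}, there is a parabolic subgroup $\mathbf P_x$ of $\Aut(\fs_x)^\circ$ which contains the image of $G_x$, and whose unipotent radical $\mathbf N_x$ contains the image of the unipotent radical of $G_x$.

\smallskip\noindent\emph{Step 3: the periods of $\Sigma$.}
Fix $w\in\{v,v'\}$. We may assume that $\Sigma$ lies in one residue disc at $w$. The Gauss--Manin connection identifies the spaces $V_{x,\mathrm{dR}}\otimes_w\CC$, together with $\varphi$ and $\fh_x$; see \cite[\S3]{LV}. We may assume that the factor corresponding to $\fs_x$ is independent of $x$. Let $\mathbf S$ be its adjoint group and $\check D_w$ its flag variety. The Hodge filtration defines a $p$-adic analytic map $\Phi_w$ from the residue disc to $\check D_w$.

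Let $\overline G$ be the group attached to $D_{\mathrm{cris}}(V_x^{\mathrm{ss}})$, with Frobenius $\overline\varphi$ and filtration $\overline F$. These data do not depend on $x$. Choose a Levi subgroup of $G_x$ containing $\varphi_s$. It gives a homomorphism $j_x:\overline G\to\mathbf P_x\subset\mathbf S$ with
\[
j_x(\overline\varphi_s)=\operatorname{Ad}\varphi_s\qquad\text{and}\qquad\Phi_w(x)\in\mathbf N_x\cdot j_x(\overline F).
\]
Choose a Levi subgroup of $\mathbf P_x$ containing $j_x(\overline G)$, and a maximal torus of it. The sum $\lambda_x$ of the coroots of $\mathbf N_x$ is a cocharacter which defines $\mathbf P_x$ and centralizes $j_x(\overline G)$.

The homomorphisms $(j_x,\lambda_x):\overline G\times\mathbb G_m\to\mathbf S$ give $\operatorname{Lie}\mathbf S$ only finitely many module structures up to isomorphism. Indeed, it is a $\overline G$-submodule of $\End V_x^{\mathrm{ss}}$, and the weights of $\lambda_x$ are bounded. These homomorphisms therefore fall into finitely many $\mathbf S$-conjugacy classes, by Richardson's tangent space argument \cite{Ric}.

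Shrink $\Sigma$ so that there is one class at $v$ and one at $v'$, and fix $x_0\in\Sigma$. An element conjugating $(j_{x_0},\lambda_{x_0})$ to $(j_x,\lambda_x)$ commutes with $\operatorname{Ad}\varphi_s$. It thus lies in the centralizer $\mathbf C$ of the maximal torus $\mathbf T$ of $\mathbf L=j_{x_0}(\overline G)$ generated by $\operatorname{Ad}\varphi_s$. We conclude that
\[
\Phi_w(\Sigma)\subset\Xi_w:=\overline{\mathbf C\,\mathbf N_{x_0}\cdot j_{x_0}(\overline F)}.
\]

\smallskip\noindent\emph{Step 4: we have $\codim\Xi_w\le\dim Z$.}
This is the argument of \cite[\S9]{LV}. By compactness, there is a $\QQ_p$-point $y$ of the residue disc all of whose neighbourhoods meet $\Sigma$ in a Zariski dense set. View $y$ as a complex point. The $p$-adic and the complex period map have the same formal expansion at $y$. If $\codim\Xi_w>\dim Z$, then by \ref{H4} no component of the complex germ $\Phi^{-1}(\Xi_w)$ at $y$ is Zariski dense. So a non-zero regular function lies in the ideal of this germ, and hence in the ideal of its completion. This function vanishes on $\Phi_w^{-1}(\Xi_w)$ near $y$, which contradicts the choice of $y$.

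\smallskip\noindent\emph{Step 5: comparing the two places.}
Levi subgroups and maximal tori of $G_{x_0}$ are unique up to conjugacy. So the data $(\mathbf S,\mathbf P_{x_0},\mathbf L,\mathbf T)$ at $v$ and at $v'$ can be identified. Let $\mu$ and $\mu'$ be the two Hodge cocharacters, conjugated into $\mathbf T$. Choose $b$ by applying Lemma \ref{lem:spread} to $\mu$.

The character $\chi$ of $\mathbf L$ defines a $p$-adic character of $\operatorname{Gal}(\overline K/K)$. It is Hodge--Tate and pure of weight $0$, because it occurs in a tensor construction on $\End V_{x_0}^{\mathrm{ss}}$. It therefore comes from an algebraic Hecke character of weight $0$ \cite[Chapter III]{Ser68}. Its Hodge--Tate weights at conjugate embeddings are opposite, so $\langle\chi,\mu\rangle+\langle\chi,\mu'\rangle=0$. Adding the two inequalities given by Lemma \ref{lem:codim}, we obtain
\[
2\dim Z\ge\codim\Xi_v+\codim\Xi_{v'}\ge3bu-2bu\ge\ell/\Lambda.\qedhere
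\]
\end{proof}

\section{The level of a moving family}\label{sec:moving}

In this section we work over $\CC$. Let $Z$ be a smooth connected quasi-projective variety. Let $f:\XX\to Z$ be smooth and projective, with connected fibres of dimension $n\ge1$. Let $g:Y\to\XX$ be smooth and projective, and let $\VV$ be a subvariation of a Tate twist of some $R^ig_*\QQ$. We assume:
\begin{enumerate}[label=(\alph*)]
\item\label{a} the monodromy algebra $\fg$ of $\VV$ is the same on $\XX$ as on a fibre of $f$;
\item\label{b} the period map of $\VV$ is an immersion on some fibre of $f$.
\end{enumerate}
Put $\WW=\bigotimes_p\bigwedge^{\rk F^p}\VV$. Its top Hodge piece is the line bundle $\LL=\bigotimes_p\det F^p$. Let
\[
\MM_k=R^nf_*\WW^{\otimes k}.
\]
This is a variation on $Z$. Its top Hodge piece is $E_k=f_*(\omega_{\XX/Z}\otimes\LL^k)$, and the Hodge metric on $E_k$ is the $L^2$ metric \cite[\S2]{Zuc}.

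Choose $a$ such that $\WW$ is a summand of $\VV^{\otimes a}$. Let $g_k:Y_k\to Z$ be the $ak$-fold fibre power of $Y$ over $\XX$, viewed over $Z$.

\begin{lemma}\label{lem:rank}
The local system $\MM_k$ is a summand of $R^jg_{k*}\QQ$ for some $j$. There is an integer $e$ such that, for $k$ large, every irreducible constituent of $R^jg_{k*}\CC$ has rank at most $k^e$.
\end{lemma}
\begin{proof}
The Leray spectral sequence of $Y_k\to\XX\to Z$ degenerates, by Deligne's theorem. So the cohomology of $Y_k$ over $Z$ is the sum of the $R^qf_*\mathbb U$, where $\mathbb U$ runs over the irreducible constituents of $(\bigoplus_sR^sg_*\CC)^{\otimes ak}$. This proves the first claim. Each $\mathbb U$ is an irreducible representation of a fixed reductive group, with weights of size $O(k)$. Its rank is thus polynomially bounded in $k$. A fibre of $f$ is a finite CW complex, so $\rk R^qf_*\mathbb U=O(\rk\mathbb U)$.
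\end{proof}

\begin{theorem}\label{thm:growth}
If the period map of $\VV$ on $\XX$ has generic rank greater than $n$, then $\ell(\MM_k)/\log^2k$ is unbounded.
\end{theorem}

Assume from now on that the generic rank is greater than $n$. Choose a smooth connected locally closed curve $B\subset Z$ such that the period map is an immersion on each fibre $X_t$ over $B$, and has generic rank $n+1$ on $\XX_B$. Let $t$ be a local coordinate on $B$.

The curvature form $\omega$ of $\LL$ is real analytic. Its value on a tangent vector $\eta$ is $\langle\theta(\eta),\theta(\eta)\rangle$, where $\langle A,A'\rangle=\tr(AA'^*)$. In particular, $\omega$ is a K\"ahler form on each $X_t$. Let $\xi$ be the lift of $\partial_t$ which is $\omega$-orthogonal to the fibres, and put
\[
c=\langle\theta(\xi),\theta(\xi)\rangle,\qquad\zeta=\sqrt{-1}\,[\xi,\bar\xi].
\]
Since $\omega$ is closed, horizontal transport along a path $\sigma$ from $0$ to $t$ is a symplectomorphism $h_\sigma:X_0\to X_t$. For the same reason, the vertical vector field $\zeta$ is, up to sign, the Hamiltonian vector field of $c$ on each fibre.

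\subsection{The horizontal derivatives of $c$}

The statements of this subsection are local on $\XX_B$. We may therefore pass to a finite \'etale cover on which the monodromy group is connected. Let $\fg=\bigoplus\fg_\alpha$ be the decomposition into $\QQ$-simple ideals, with period maps $\Phi_\alpha$. By \ref{a}, each $\Phi_\alpha$ is non-constant on each fibre. Call $\alpha$ \emph{moving} if $d\Phi_\alpha(\xi)$ is not identically zero. At least one index is moving.

Fix a very general point $x_0\in\XX_B$, and centre the coordinate $t$ at $f(x_0)$. Precisely, we require the following.
\begin{itemize}
\item The point $x_0$ is Hodge generic.
\item We have $d\Phi_\alpha(\xi)\ne0$ at $x_0$ for all moving $\alpha$.
\item Each product of some of the $\Phi_\alpha$ has constant rank along the fibres near $x_0$.
\item We have $\zeta(x_0)\ne0$, unless $\zeta$ vanishes identically.
\end{itemize}

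\begin{proposition}\label{prop:arc}
Let $I\subset X_0$ be a short real analytic arc through $x_0$ on which $\Phi_\alpha$ is non-constant for some moving $\alpha$. Then the restrictions to $I$ of the functions $\xi^jc$, $j\ge0$, span an infinite-dimensional space.
\end{proposition}
\begin{proof}
We first express these functions in holomorphic terms. Let $x\in I$. On the open cell of the flag variety centred at $\Phi(x)$, write a point as $\exp(z)\Phi(x)$ with $z\in\fg_x^{<0}$. For $\eta\in T_x\XX_B$, put
\[
\lambda_{x,\eta}=\langle z^{(-1)},\theta(\eta)\rangle,
\]
where $z^{(-1)}$ is the component of $z$ of degree $-1$. This is a linear function on the cell. We also regard it as a function on $\XX_B$ near $x$.

Let $e_x\in\LL_x$ be a unit vector, and let $q$ be the flat Hermitian form on $\WW$ which is positive on $\LL$. Then $s=\exp(z)e_x$ is a holomorphic section of $\LL$, and $\phi=-\log q(s,s)$ is a potential for $\omega$. In local coordinates $(t,y_1,\dots,y_n)$ we have
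\[
\xi(t)=1,\qquad\xi(\partial_{\bar y_j}\phi)=0,\qquad\xi(\partial_{\bar t}\phi)=c.
\]
These identities are real analytic, and $\xi$ has type $(1,0)$. So we may regard the antiholomorphic coordinates as independent variables and freeze them at $x$. Since $q(s,e_x)=1$, the function $\partial_{\bar\eta}\phi$ then becomes $-q(s,\theta(\eta)e_x)=\lambda_{x,\eta}$.

Let $\gamma_x(t)$ be the holomorphic section of $f$ through $x$ on which $\lambda_{x,\eta}=0$ for all $\eta\in T_xX_0$. It is the integral curve of the frozen vector field $\xi$, and it depends real analytically on $x$. Put $F_x(t)=\lambda_{x,\xi(x)}(\gamma_x(t))$. Then
\[
F_x(0)=0\qquad\text{and}\qquad F_x^{(j+1)}(0)=(\xi^jc)(x).
\]
It therefore suffices to show that the germs $F_x$, $x\in I$, span an infinite-dimensional space.

Let $\fg'$ be the sum of the $\fg_\alpha$ for which $\alpha$ is moving and the germ $\Phi_\alpha\circ\gamma_x$ depends on $x\in I$. By hypothesis, $\fg'\ne0$. Let $\fg''$ be the complementary ideal. Write $\Phi',\Phi''$ for the two period maps and $\check D',\check D''$ for their targets. If $\fg_\alpha\subset\fg''$, then $\Phi_\alpha(\gamma_x(t))$ is independent of $x$ when $\alpha$ is moving, and independent of $t$ otherwise.

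Let $x_1,\dots,x_m\in I$ be very general. Let $W\subset\XX_B^m$ be the Zariski closure of the germ $\gamma=(\gamma_{x_1},\dots,\gamma_{x_m})$.

\smallskip\noindent\emph{The monodromy of $W$.}
We claim that the monodromy algebra of $\bigoplus_i\operatorname{pr}_i^*\fg'$ on $W$ is $\fg'^{\,m}$. For very general $t_0$, the arc $J=\{\gamma_x(t_0):x\in I\}$ contains a Hodge generic point, and every factor of $\Phi'$ is non-constant on it. By \ref{H2}, the monodromy algebra of $\fg'$ on the Zariski closure $\overline J$ is all of $\fg'$. The point $\gamma(t_0)\in J^m$ is Hodge generic in $\overline J{}^m$, so its Mumford--Tate algebra contains $\fg'^{\,m}$. By \ref{H2} again, the monodromy algebra of $W$ is a rational ideal of $\fg'^{\,m}$. It contains every $\QQ$-simple factor, because $\gamma_x'(0)=\xi(x)$ and the factors of $\fg'$ are moving. This proves the claim.

Let $\delta$ be the transcendence degree over $\CC$ of the field generated by the coordinates of $\gamma$ and of the $\Phi'\circ\gamma_{x_i}$. By \ref{H4},
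\begin{equation}\label{eq:lower}
\delta\ge1+m\dim\check D'.
\end{equation}

\smallskip\noindent\emph{An upper bound for $\delta$.}
Let $n'$ be the dimension of the kernel of $d\Phi''$ on the vertical tangent spaces near $x_0$. Consider the germ of tuples $(w_1,\dots,w_m)$ in a common fibre of $f$ such that, for each $\fg_\alpha\subset\fg''$ and each $i$,
\[
\Phi_\alpha(w_i)=\Phi_\alpha(w_1)\ \text{ if $\alpha$ is moving},\qquad\Phi_\alpha(w_i)=\Phi_\alpha(x_i)\ \text{ otherwise}.
\]
This germ contains $\gamma$ and has dimension at most $n+1+(m-1)n'$. By \ref{H3}, the same bound holds for $\dim W$.

The ideals $\fg'$ and $\fg''$ are orthogonal. The $\lambda_{x_i,\eta}$ with $\eta$ vertical and $d\Phi''(\eta)=0$ give $n'$ independent linear functions on the cell of $\check D'$. They vanish on $\Phi'\circ\gamma_{x_i}$. Write $\lambda_{x_i,\xi(x_i)}=\lambda_i'+\lambda_i''$ according to the two ideals. The $\fg'$-component of $\theta(\xi)$ is non-zero and orthogonal to these $\theta(\eta)$. So $\lambda_i'$ is independent of those $n'$ functions.

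Suppose that $F_{x_1},\dots,F_{x_m}$ satisfy $\varrho$ independent linear relations. Each $\lambda_i''\circ\gamma_{x_i}$ is a rational function of $\Phi''\circ\gamma_{x_1}$. Over the field generated by $\Phi''\circ\gamma_{x_1}$, the coordinates of the $\Phi'\circ\gamma_{x_i}$ therefore satisfy $mn'+\varrho$ independent affine equations. Thus
\[
\delta\le n+1+(m-1)n'+\dim\check D''+(m\dim\check D'-mn'-\varrho).
\]
Comparing with \eqref{eq:lower} gives $\varrho\le n+\dim\check D''$. Since $m$ is arbitrary, the proposition follows.
\end{proof}

Let $\psi_\tau$ be the flow of $\zeta$ on $X_0$. For a path $\sigma$ starting at $0$ in a small closed disc $\Delta\subset B$, put $c_\sigma=c\circ h_\sigma$. This is a function on $X_0$.

\begin{corollary}\label{cor:orbit}
For every $d$ there are paths $\sigma_0,\dots,\sigma_d$ and a neighbourhood $O\subset X_0$ of $x_0$ such that $c_{\sigma_0},\dots,c_{\sigma_d}$ are linearly independent on the $\psi$-orbit of each point of $O$.
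\end{corollary}
\begin{proof}
If $\zeta$ vanished identically, then $c$ would be a function of $t$. Each $\xi^jc$ would be constant on $X_0$, contrary to Proposition \ref{prop:arc}. So $\zeta(x_0)\ne0$.

If $\alpha$ is not moving, then $\xi$ and $\bar\xi$ annihilate $\Phi_\alpha$, and so does $\zeta$. Since $\Phi$ is an immersion on $X_0$, Proposition \ref{prop:arc} applies to a short arc $I$ of the orbit of $x_0$. Each $\xi^jc$ is a limit of linear combinations of the $c_\sigma$. So the $c_\sigma|_I$ also span an infinite-dimensional space. Choose $\sigma_j$ and $\tau_i$ with $\det\big(c_{\sigma_j}(\psi_{\tau_i}x_0)\big)_{0\le i,j\le d}\ne0$. This condition is open in $x_0$.
\end{proof}

\subsection{The top Hodge bundle}

Let $\Pi$ be the orthogonal projection from $L^2(X_t,\omega_{X_t}\otimes\LL^k)$ onto $E_{k,t}$. For a smooth function $\beta$ on $X_t$, let $T_\beta=\Pi\beta$ be the associated Toeplitz operator on $E_{k,t}$. Let $\Theta$ be the curvature of $E_k$ in the direction $(\partial_t,\partial_{\bar t})$. Let $P_\sigma$ be parallel transport for the Chern connection of $E_k$. Sharper forms of the following estimates are known \cite{Ber,MZ,Ioo}. We include the short proof.

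\begin{lemma}\label{lem:toeplitz}
Fix a path $\sigma$ in $\Delta$ from $0$ to $t$ and a smooth function $\beta$ on $X_t$. In operator norm, as $k\to\infty$,
\begin{enumerate}
\item $(1-\Pi)\beta\,\Pi=O(k^{-1/2})$;
\item $P_\sigma^{-1}T_\beta P_\sigma=T_{\beta\circ h_\sigma}+O(k^{-1/2})$;
\item $\Theta=kT_c+O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
H\"ormander's estimate gives $\|(1-\Pi)s\|^2\le k^{-1}\|\bar\partial s\|^2$ for every smooth section $s$ on $X_t$. This proves (1).

Let $\nabla$ be the Chern connection of $\omega_{\XX/Z}\otimes\LL^k$. Horizontal transport preserves volume, so $\nabla_\xi$ and $\nabla_{\bar\xi}$ define a unitary connection on the bundle of $L^2$ spaces. Its compression by $\Pi$ is the Chern connection of $E_k$. Let $A=(1-\Pi)\nabla_\xi$ be the second fundamental form of $E_k$.

Let $s$ be a holomorphic section. Since $\xi$ is $\omega$-orthogonal to the fibres, the curvature of $\LL^k$ does not contribute to the vertical $\bar\partial$ of $\nabla_\xi s$. Hence
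\[
\|\bar\partial\nabla_\xi s\|\ll\|s\|+\|\nabla^{X_t}s\|\ll k^{1/2}\|s\|,
\]
by Bochner's formula. H\"ormander's estimate now gives $A=O(1)$.

For (2), extend $\beta$ to be constant along the horizontal lifts of $\sigma$. Let $s,s'$ be parallel unit sections of $E_k$ along $\sigma$. Their $\nabla$-derivatives are orthogonal to $E_k$ and of size $O(1)$. By (1), the derivative of $(\beta s,s')_{L^2}$ along $\sigma$ is $O(k^{-1/2})$.

For (3), the operator $\Theta$ differs from $\Pi[\nabla_\xi,\nabla_{\bar\xi}]$ by $A^*A$, and
\[
[\nabla_\xi,\nabla_{\bar\xi}]=kc+O(1)+\nabla_{[\xi,\bar\xi]}.
\]
If $\eta$ is a vertical vector field and $s,s'$ are holomorphic, integration by parts gives $(\nabla_\eta s,s')_{L^2}=-((\operatorname{div}\eta^{1,0})s,s')_{L^2}$. So the last term contributes $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Suppose that $\ell(\MM_k)=O(\log^2k)$. Let $\fh_k$ be the complex monodromy algebra of $\MM_k$ on $Z$. Apply \ref{H1} on a finite \'etale cover of $Z$ with connected monodromy group. Over $\Delta$, the variation $\MM_{k,\CC}$ is then an orthogonal sum of complex variations $U$ which are irreducible under $\fh_k$. So $E_k$ is the orthogonal sum of the subbundles $E_U=E_k\cap U$, and these are preserved by the Chern connection.

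Write $U=\bigotimes U_\fs$, where $\fs$ runs over the simple factors of $\fh_k$ which act non-trivially on $U$. By Lemma \ref{lem:rank}, $\dim U\le k^e$, so there are $O(\log k)$ such factors. Call $\fs$ \emph{large} for $U$ if $a(U_\fs)>k^{1/2}$. Apply Lemma \ref{lem:reps}(2) with $\rho=2e+1$. It shows that, for $k$ large, the ranks of the large factors add up to at most $2e$. Their dimensions thus add up to at most a constant $d$, independent of $k$ and $U$. Choose $\sigma_0,\dots,\sigma_d$ and $O$ as in Corollary \ref{cor:orbit}.

The curvature of the Hodge bundles of $\MM_k$ is $[\theta^*,\theta]\in\fh_k$. Their Chern connection differs from the flat connection by a form with values in $\fh_k$. Transporting the curvature back along $\sigma_j$ therefore gives an element $H_j\in\fh_k$ at $t=0$. By Lemma \ref{lem:toeplitz},
\begin{equation}\label{eq:symbol}
H_j|_{E_{k,0}}=kT_{c_{\sigma_j}}+O(k^{1/2}).
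\end{equation}
Apply Lemma \ref{lem:schwarz} to each variation $\fs$ on a disc slightly larger than $\Delta$. It shows that $\ad H_j$, which is self-adjoint, has eigenvalues $O(\log^4k)$. By Lemma \ref{lem:reps}(1), the components of $H_j$ in the factors which are not large for $U$ act on $U$ with total norm $O(k^{1/2}\log^6k)$.

Some linear combination of $H_0,\dots,H_d$ has no component in the large factors. So, by \eqref{eq:symbol} and Lemma \ref{lem:toeplitz}(1), for each $U$ there is a unit vector $(b_j)\in\CC^{d+1}$ such that
\begin{equation}\label{eq:small}
\Big\|\sum_jb_jc_{\sigma_j}\,s\Big\|\ll k^{-1/2}(\log k)^6\,\|s\|\qquad\text{for all }s\in E_{U,0}.
\end{equation}

For $E_U\ne0$, let $m_U$ be the average of the probability measures $|s|^2$ on $X_0$, as $s$ runs over an orthonormal basis of $E_{U,0}$. The average of the $m_U$, weighted by $\rk E_U$, is the normalized Bergman measure. It converges to the normalized volume form $\omega^n$ \cite[Theorem 4.1.1]{MaMa}. Fix a non-zero smooth function $\beta_0\ge0$ with support in $O$. For each large $k$ we can then choose $U$ so that $\int\beta_0\,dm_U$ is bounded away from zero. Pass to a subsequence along which $m_U$ converges weakly to a measure $m$ and the vectors $(b_j)$ converge. The support of $m$ meets $O$. By \eqref{eq:small}, a non-trivial linear combination of the $c_{\sigma_j}$ vanishes on this support.

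If $\sigma$ is a loop, then $P_\sigma$ is unitary and preserves $E_{U,0}$. By Lemma \ref{lem:toeplitz}(2), $m$ is invariant under $h_\sigma$. Letting $\sigma$ run over smaller and smaller squares, we obtain $\int\zeta(\beta)\,dm=0$ for every smooth $\beta$. So $m$ is invariant under $\psi$, and its support contains the orbit of a point of $O$. This contradicts Corollary \ref{cor:orbit}.
\end{proof}

\section{Proof of Main Theorem}

We first combine the results of the last two sections.

\begin{theorem}\label{thm:rank}
Let $Y\to\XX\to Z$ be defined over $K$, and suppose that over $\CC$ it satisfies, together with $\VV$, the hypotheses of Section \ref{sec:moving}, including \ref{a} and \ref{b}. If $Z$ has dense integral points, then the period map of $\VV$ on $\XX$ has generic rank $n$.
\end{theorem}
\begin{proof}
The families $g_k:Y_k\to Z$ are defined over $K$. By Lemma \ref{lem:rank}, every simple factor of the monodromy algebra of $R^jg_{k*}\QQ$ has dimension at most $k^{2e}$ for $k$ large. Theorem \ref{thm:level} shows that this variation has level $O(\log^2k)$. The same then holds for its summand $\MM_k$, and Theorem \ref{thm:growth} gives the result.
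\end{proof}

We will use the following standard reduction. Suppose we are given an infinite set of $\OO$-points of a quasi-projective $\OO$-scheme $\mathcal H$. Choose a closed subset of $\mathcal H_K$ which is minimal among those containing infinitely many of them. It is geometrically irreducible, and these points are dense in it. Let $Z$ be a projective resolution of its singularities. After enlarging $S$, the resolution extends to a proper morphism of models. All but finitely many of our points on this closed subset then lift to integral points of $Z$. Thus $Z$ has dense integral points, and each dense open subset of $Z$ contains infinitely many of the given points.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $n=\deg P\ge1$. The pairs $(X,Y)$ which satisfy (1), and for which $g$ is smooth, are parametrized by an open subscheme $\mathcal H$ of a relative Hilbert scheme. Suppose that infinitely many pairs as in the theorem have pairwise non-isomorphic $X_{\overline K}$. Construct $Z$ as above, and let $Y\to\XX\to Z$ be the universal family.

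Let $\VV\subset\End R^ig_*\QQ$ be the monodromy algebra of $R^ig_*\QQ$ along the fibres of $\XX\to Z$. The image of the fundamental group of a fibre is normal in $\pi_1(\XX)$. So $\VV$ is an ideal of the monodromy algebra on $\XX$, and it is a subvariation of a Tate twist of the cohomology of $Y\times_\XX Y$ over $\XX$. Its own monodromy algebra is $\ad\VV$, both on $\XX$ and on a fibre, so \ref{a} holds. The Higgs field of $R^ig_*\QQ$ in a vertical direction lies in $\VV_\CC$, and $\ad$ is faithful, so \ref{b} holds.

By Theorem \ref{thm:rank}, the period map of $\VV$ has generic rank $n$. Restrict to the dense open subset of $Z$ over which it is an immersion on the fibres. There the kernel of its differential is a holomorphic complement to the vertical tangent bundle. So the family $\XX$ is locally trivial over this open set, and its fibres are all isomorphic. This is a contradiction. We conclude that the $X_{\overline K}$ fall into finitely many isomorphism classes.

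It remains to bound the twists, which we do as in \cite[Theorem 4.23]{JL}. Fix $X$, and enlarge $S$ so that $\Aut(X)$ is finite \'etale over $\OO$. Let $X'$ satisfy (1), with $X'_{\overline K}\cong X_{\overline K}$. The scheme of isomorphisms from $X$ to $X'$ is finite over $\OO$, by the Matsusaka--Mumford theorem. It is therefore a torsor under $\Aut(X)$. By the Hermite--Minkowski theorem, there are only finitely many such torsors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
If $n=\deg P$ is zero, the monodromy condition forces $\mathcal M_K$ to be a point. So assume $n\ge1$. The smooth subschemes contained in $\mathcal M$ with geometrically connected fibres form a locally closed subscheme $\mathcal H$ of the Hilbert scheme. If the theorem fails, construct $Z$ as above, with universal family $\XX\to Z$.

The pull-back of $\VV$ along $\XX\to\mathcal M_K$ satisfies \ref{b}. It satisfies \ref{a} because its monodromy algebra lies between that of a fibre and that of $\mathcal M_\CC$. The period map of $\mathcal M_\CC$ is an immersion, so Theorem \ref{thm:rank} shows that the image of $\XX$ in $\mathcal M_K$ has dimension $n$. Since $\XX$ is irreducible, all the fibres are the same subvariety of $\mathcal M_K$. This contradicts the construction of $Z$.
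\end{proof}

\end{document}
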